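\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\C{{\mathbb C}}
\def\H{{\mathbb H}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\CE{{\cal E}}
\def\CO{{\cal O}}
\def\CP{{\cal P}}
\def\CR{{\cal R}}
\def\CS{{\cal S}}
\def\eps{\varepsilon}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\la{\lambda}
\def\La{\Lambda}
\def\ev{\operatorname{ev}}
\def\vol{\operatorname{vol}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\PSL{{\rm PSL}}
\def\SL{{\rm SL}}
\def\prf{\par\vspace{5pt}\noindent{\bf Proof: }}
\def\qed{\hfill$\square$\par\medskip}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Failure of the Ramanujan--Petersson bound for non-arithmetic Kleinian groups}
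\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\newpage
\section{Introduction}

Let $\H=\{P=(z,y):z\in\C,\ y>0\}$ be hyperbolic three-space and let
$G=\PSL_2(\C)$ be its group of orientation preserving isometries. We show that
the Ramanujan--Petersson bound for the Fourier coefficients of cusp forms does
not extend to non-arithmetic lattices in $G$.

The volume element of $\H$ is $dz\,dy/y^3$, and the Laplace operator is
$\Delta=-y^2(4\partial_z\partial_{\bar z}+\partial_y^2)+y\partial_y$. Put
$\psi(w)=e^{2\pi i\Re w}$. Let $\Ga\subset G$ be a lattice with a cusp at
$\infty$. A \emph{cusp form} for $\Ga$ is a function $u\in L^2(\Ga\backslash\H)$
with $\Delta u=(1-\mu^2)u$ whose mean over every closed horosphere vanishes.
It has an expansion
\begin{equation}\label{fourier}
u(z,y)=\sum_{\xi\ne0}a(\xi)\,yK_\mu(2\pi|\xi|y)\,\psi(\xi z),
\end{equation}
where $a(\xi)$ is zero outside a lattice in $\C$. Cusp forms are bounded, and
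this gives the mean square bound
\begin{equation}\label{meansquare}
\sum_{|\xi|\le X}|a(\xi)|^2\ll X^2
\end{equation}
and the \emph{Hecke bound} $a(\xi)\ll|\xi|$. The
\emph{Ramanujan--Petersson bound} is the assertion
\begin{equation}\label{RP}
a(\xi)\ll_{u,\eps}|\xi|^\eps\qquad\text{for every }\eps>0.
\end{equation}

For congruence groups (\ref{RP}) is a standard conjecture, known with exponent
$\frac7{32}+\eps$ by \cite{BB}. For general lattices in $G$ the Hecke bound was
first improved by Sarnak \cite{Sa94}. He also suggested that (\ref{RP}) might
hold without any assumption of arithmeticity, see \cite{BR}, \S0.7. His method
was carried over to $\SL_2(\R)$ by Petridis \cite{Pe} and developed further by
Bernstein and Reznikov \cite{BR} and by Kr\"otz and Stanton \cite{KS}. For
holomorphic forms see \cite{Go}, and \cite{Ra} for a recent discussion. The
only examples known to us in which (\ref{RP}) fails for a lattice in $G$ are
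metaplectic theta series (cf. \cite{We,Ku}). These live on noncongruence
subgroups of Bianchi groups and have exceptional eigenvalues, less than $1$.
They leave the question open for non-arithmetic lattices, and also for forms
with eigenvalue at least $1$.

We answer both questions in the negative. Let $\CO=\Z[i]$. By Theorem
\ref{main}, for every $\eps>0$ there are a non-arithmetic lattice $\Ga$, a
positive integer $d$, and a sequence of cusp forms for $\Ga$ with eigenvalues
tending to infinity, each of which satisfies
\begin{equation}\label{result}
\sum_{m\in\CO,\ 0<|m|^2\le X}\left|a\left(\frac{m^2}{2d}\right)\right|
\ \gg\ X^{\frac32-\eps}\qquad\text{as }X\to\infty.
\end{equation}
The sum has $O(X)$ terms, so $|a(\xi)|\gg|\xi|^{\frac12-\eps}$ for infinitely
many $\xi$. By (\ref{meansquare}) and the Cauchy--Schwarz inequality the number
$\frac32$ in (\ref{result}) cannot be increased for any lattice. We do not
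decide the corresponding question for Fuchsian groups.

The lattices are built from the Picard group $\La=\PSL_2(\CO)$. Let $\La(n)$ be
the image in $\La$ of the matrices congruent to $1$ modulo $n$. For a large prime
$\ell$ we cut the manifold $M=\La(\ell)\backslash\H$ along a totally geodesic
surface with a wide collar and turn the new boundary into a mirror. This gives
a group $\tilde\Ga$, and $\Ga$ is a subgroup of finite index in it. Doubles of
this kind were introduced by Agol \cite{Ago} and Belolipetsky and Thomson
\cite{BT}, and their non-integral traces were studied by Mila \cite{Mi}. We
treat forms for $\Ga$ as forms for $\tilde\Ga$ with values in a representation
$\tilde\eta$ of finite image (cf. \cite{DH}, \S1). They make up a Hilbert space
$L^2(\tilde\eta)$.

No nonzero theta series is invariant under $\Ga$. However, $\tilde\Ga$ acts on a
Hilbert space $W$ of vector valued theta series of growing level by a unitary
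representation $\rho$. Let $L^2(\rho)$ be the space of square integrable
$\rho$-equivariant functions $\Phi\colon\H\to W$. The values of $\Phi$ are
themselves functions on $\H$, so there is an unbounded \emph{evaluation map}
$$
\ev\Phi(P)=\Phi(P)(P).
$$
We show that $\Delta$ has a nonempty finite set of eigenvalues $1-\nu^2$ close
to zero on $L^2(\rho)$, followed by a gap which does not depend on $\ell$. The
eigenspaces $\CE_\nu$ lie in the domain of $\ev$ (Lemma \ref{agmon}), and their
images involve infinitely many cusp forms (Theorem \ref{infinite}). The
integral of a cusp form against a theta series at height $e^{-t}$ sees only the
coefficients at squares, as in Shimura's integral \cite{Sh}. It equals the
inner product of the cusp form with $\ev E_t$, where $E_t\in L^2(\rho)$ is an
incomplete Eisenstein series. Theorem \ref{asymptotic} says that the diagram
$$
\begin{array}{ccc}
L^2(\rho)&\xrightarrow{\ \text{projection}\ }&\bigoplus_\nu\CE_\nu\\[4pt]
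{\scriptstyle\ev}\big\downarrow&&\big\downarrow{\scriptstyle\ev}\\[4pt]
L^2(\tilde\eta)&=&L^2(\tilde\eta)
\end{array}
$$
commutes on $E_t$ up to an error of smaller exponential order. This leads to
(\ref{result}).

We use one symbol for a representation and its space, and write
$$
S=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
T_b=\begin{pmatrix}1&b\\0&1\end{pmatrix}.
$$
Thus $S(z,y)=(-\bar z,y)/(|z|^2+y^2)$ and $T_b(z,y)=(z+b,y)$. The following
facts are taken from the literature.
\begin{enumerate}
\item[(F1)] The group $\SL_2(\CO)$ is generated by the $T_b$ and $ST_bS^{-1}$
with $b\in\CO$. The group $\La$ has one cusp, and every $\La$-orbit in $\H$
contains a point with $y\ge\frac12$ (\cite{EGM}, Chap.~7).
\item[(F2)] On the functions of mean zero in $L^2(\La(n)\backslash\H)$ one has
$\Delta\ge\frac34$ (\cite{Sa83}; \cite{EGM}, Chap.~7).
\item[(F3)] For every lattice in $G$ the spectrum of $\Delta$ below $1$ is
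discrete. The $L^2$-functions with vanishing horospherical means have an
orthonormal basis of cusp forms, finitely many of which have eigenvalue below
any given bound (\cite{EGM}, Chap.~6).
\item[(F4)] The traces of an arithmetic lattice in $G$ are algebraic integers
(\cite{MR}, Thm.~8.3.2).
\end{enumerate}
Since $\operatorname{diag}(i,-i)$ conjugates $T_b$ to $T_{-b}$, it follows from
(F1) that $\La$ has finitely many characters, all with values $\pm1$. Up to and
including Lemma \ref{constantterm} all implied constants are absolute.

\section{Theta series}

For $k\ge1$ let $d_k=4\cdot3^k$. Let $\CS_k$ be the space of functions $\phi$ on
$\CO/d_k\CO=\CO/4\CO\times\CO/3^k\CO$ which are odd in each of the two variables.
Such a function is even and vanishes at $0$. Put
\begin{equation}\label{theta}
\theta_\phi(z,y)=y^{\frac12}\sum_{m\in\CO}\phi(m)\,e^{-2\pi|\xi_m|y}\,\psi(\xi_mz),
\qquad\xi_m=\frac{m^2}{2d_k}.
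\end{equation}
Every term is an eigenfunction of $\Delta$ with eigenvalue $\frac34$, and
$\theta_\phi$ determines $\phi$. Let $\Theta_k$ be the space of these series,
with the norm
$$
\norm{\theta_\phi}^2=\frac1{d_k}\sum_{m\bmod d_k}|\phi(m)|^2.
$$
Let $\Sigma_0$ be the plane $|z|^2+y^2=3$. The reflection in $\Sigma_0$ is
$r_0(z,y)=3(z,y)/(|z|^2+y^2)$.

\begin{proposition}\label{weil}
{\rm(Weil representation; cf. \cite{We})}
\begin{enumerate}
\item[{\rm(1)}] The group $\La$ acts unitarily on $\Theta_k$ by
$f\mapsto f\circ\la^{-1}$, and $\La(2d_k)$ acts by scalars.
\item[{\rm(2)}] One has an isometric inclusion $\Theta_k\subset\Theta_{k+2}$,
and $f\mapsto f\circ r_0$ maps $\Theta_k$ isometrically into $\Theta_{k+1}$.
\item[{\rm(3)}] For $f\in\Theta_k$ one has $\sup_\H|f|\ll6^k\norm f$.
\end{enumerate}
\end{proposition}

\prf
Write $d=d_k$. On the space of all functions on $\CO/d\CO$ define the unitary
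operators
$$
R_{T_b}\phi(m)=\psi\left(\frac{bm^2}{2d}\right)\phi(m),\qquad
R_S\phi(m)=\frac1d\sum_{n\bmod d}\psi\left(\frac{mn}d\right)\phi(n).
$$
The two sign changes which define $\CS_k$ are of the form $m\mapsto jm$ with
$j\in\Z$ and $j^2\equiv1\bmod2d$. They commute with these operators, so $\CS_k$
is preserved. Clearly $\theta_\phi\circ T_b=\theta_{R_{T_b}\phi}$. For the
Gaussian $G_P(w)=y^{1/2}e^{-\pi|w|^2y/d}\psi(w^2z/2d)$ one has
$$
G_{SP}(w')=\frac1d\int_\C G_P(w)\,\psi\left(\frac{ww'}d\right)dw,
$$
and Poisson summation gives $\theta_\phi\circ S=\theta_{R_S\phi}$. So $\La$ acts
unitarily.

For a column $v=(c,a)^t\in\CO^2$ put
$$
X_v\phi(m)=\psi\left(\frac{2cm+ac}{2d}\right)\phi(m+a).
$$
This depends only on $v$ modulo $2d$, and substitution shows
$R_\ga^{-1}X_vR_\ga=X_{\ga v}$ for $\ga=S$ and $\ga=T_b$. If $\ga=\ga_1\cdots\ga_n$
is a word in these matrices and $R=R_{\ga_n}\cdots R_{\ga_1}$, then
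$\theta_\phi\circ\ga=\theta_{R\phi}$ and $R^{-1}X_vR=X_{\ga v}$. For
$\ga\equiv1\bmod2d$ the operator $R$ therefore commutes with all translations
and all multiplications by characters. Hence it is scalar, which proves (1).

Given $\phi\in\CS_k$, define $\phi'\in\CS_{k+2}$ by $\phi'(3m)=\phi(m)$ and
$\phi'=0$ outside $3\CO$. Then $\theta_{\phi'}=\theta_\phi$, and the two norms
agree. Next, $r_0(P)=\iota S(P/3)$ with $\iota(z,y)=(-\bar z,y)$. Composition with
$\iota$ replaces $\phi(m)$ by $\phi(i\bar m)$. Composition with $P\mapsto P/3$
replaces $\phi$ by $3^{-1/2}\phi$, regarded as an element of $\CS_{k+1}$. Both
maps are isometric, and (2) follows.

For (3) we may assume $y\ge\frac12$ by (1) and (F1). Then
$|\phi(m)|\le d^{1/2}\norm{\theta_\phi}$ and
$\sum_{m\ne0}e^{-\pi|m|^2y/d}\ll d/y$ give
$|\theta_\phi(z,y)|\ll d^{3/2}\norm{\theta_\phi}$, and $3^{3/2}<6$.
\qed

Since $3$ is not a square in $\Q(i)$, the spaces $\bigcup_j\Theta_{2j}$ and
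$\bigcup_j\Theta_{2j+1}$ have no frequency in common. We declare them
orthogonal and let $V$ be the completion of their sum. Then $V$ is the Hilbert
sum of the $\La$-stable spaces $V_k=\Theta_k\ominus\Theta_{k-2}$, $k\ge1$, where
$\Theta_0=\Theta_{-1}=0$. The group generated by $\La$ and $r_0$ acts unitarily on
$V$. A reflection $r=\la r_0\la^{-1}$ with $\la\in\La$ maps $V_k$ into
$V_{k+1}\oplus V_{k-1}\oplus\cdots$. It is also self-adjoint, so with $V_0=0$ we have
\begin{equation}\label{band}
rV_k\subset V_{k-1}\oplus V_{k+1}.
\end{equation}

Let $\eta$ be the dual of the representation of $\La$ on $\Theta_1$, and put
$$
W=V\otimes\eta,\qquad W_k=V_k\otimes\eta,\qquad I=W^\La.
$$
The elements of $W_k$ are functions $\H\to\eta$. We write $A_k$ for the
component of $A\in W$ in $W_k$. From now on $\ell>3$ is a prime and
$U=\{T_b:b\in\ell\CO\}$.

\begin{lemma}\label{invariants}
The representation $\eta$ has finite image and no nonzero $U$-fixed vector. The
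space $I$ is nonzero and finite dimensional, and $I=W^{\La(\ell)}$.
\end{lemma}

\prf
The group $\La(24)$ acts on $\eta$ by scalars of determinant $\pm1$, so the image
is finite. Every $\phi\in\CS_1$ vanishes on $3\CO$. For $m\notin3\CO$ we have
$\ell m^2/24\notin\CO$, so the character $T_b\mapsto\psi(bm^2/24)$ of $U$ is
nontrivial. Hence neither $\Theta_1$ nor its dual has a $U$-fixed vector.

As $\Theta_1\ne0$, the space $W_1=\Theta_1\otimes\eta$ contains a nonzero
invariant. The space $I$ is the Hilbert sum of the $I\cap W_k$. Finite sums of
their elements are bounded functions whose coordinates are eigenfunctions with
eigenvalue $\frac34$ for the fixed lattice $\ker\eta$. So $\dim I<\infty$ by (F3).
Finally, the action of $T_b$ on $W_k$ depends only on $b$ modulo $2d_k$, which is
prime to $\ell$. By (F1) the groups $\La(\ell)$ and $\La$ thus have the same image
on $W_k$.
\qed

Let $B$ be the self-adjoint operator on $W$ which equals $3^{7k}$ on $W_k$. Write
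$$
A_k(z,y)=y^{\frac12}\sum_\xi\alpha_{A_k}(\xi)\,e^{-2\pi|\xi|y}\,\psi(\xi z),
$$
so that $|\alpha_{A_k}(\xi)|\le2d_k^{1/2}\norm{A_k}$. For $A$ in the domain of $B$
the series
$$
A(P):=\sum_kA_k(P),\qquad\alpha_A(\xi):=\sum_k\alpha_{A_k}(\xi)
$$
converge uniformly, and Proposition \ref{weil} gives
\begin{equation}\label{evbound}
|A(P)|\le\sum_k|A_k(P)|\ll\sum_k6^k\norm{A_k}\ll\norm{BA}.
\end{equation}

\begin{lemma}\label{injective}
If $A\ne0$ lies in the domain of $B$, then $\alpha_A(\xi)\ne0$ for some $\xi$.
\end{lemma}

\prf
For $A'\in\Theta_j\otimes\eta$ we claim that $\ip{A,A'}$ is $d_j/4$ times the
mean value over $m\in\CO$ of
$\ip{\alpha_A(m^2/2d_j),\alpha_{A'}(m^2/2d_j)}$. For $A\in W_k$ with
$k\equiv j\bmod2$ this follows from the definition of the norm and of the
inclusions in Proposition \ref{weil}. For the other parity both sides are zero.
The general case follows by uniform convergence. So $\alpha_A=0$ implies that $A$
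is orthogonal to a dense subspace.
\qed

\section{Doubled lattices}

Call a unitary representation $\sigma$ of $\La$ \emph{admissible} if it is a
Hilbert sum of finite dimensional representations, each of which is scalar on
some $\La(n)$. Thus $W$ is admissible. For a $\La(\ell)$-equivariant function
$f$ with values in $\sigma$ put
$$
\norm f_2^2=\frac1{\vol M}\int_M\norm{f(P)}^2\,dP,\qquad M=\La(\ell)\backslash\H,
$$
and let $f^\circ$ be the orthogonal projection of $f$ to the constant functions
with values in $\sigma^{\La(\ell)}$.

\begin{lemma}\label{gap}
For admissible $\sigma$ and every $\La(\ell)$-equivariant $f\colon\H\to\sigma$
with $f$ and $\nabla f$ square integrable one has
$\norm{f-f^\circ}_2\ll\norm{\nabla f}_2$.
\end{lemma}

\prf
The map $f\mapsto\big(\sigma(\la)f\circ\la^{-1}\big)_{\la\in\La/\La(\ell)}$
identifies these functions with the $\La$-equivariant functions with values in
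$\sigma\otimes\C[\La/\La(\ell)]$, and constants correspond to constants. The
latter representation is admissible. After decomposing it, we need only prove
the inequality with $\La$ in place of $\La(\ell)$ and with $\sigma$ irreducible.

For the finitely many characters this follows from (F3). If $\dim\sigma\ge2$ we
pass to $\sigma\otimes\bar\sigma$, a device familiar from property (T), cf.
\cite{BV}. Let $F$ be the trace free part of the operator $ff^*/\norm f$, with
$F=0$ where $f=0$. In the Hilbert--Schmidt norm we have
$\norm F^2\ge\frac12\norm f^2$ and $\norm{\nabla F}\le3\norm{\nabla f}$. If
$\sigma$ is scalar on $\La(n)$, then $F$ is $\La(n)$-invariant. Its mean over
$\La(n)\backslash\H$ is trace free and commutes with $\sigma$, so it vanishes.
Now (F2) gives $\frac38\norm f_2^2\le9\norm{\nabla f}_2^2$.
\qed

A Hermitian matrix $v=\begin{pmatrix}a&b\\\bar b&c\end{pmatrix}$ over $\CO$ with
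$q(v):=|b|^2-ac=3$ defines the plane $a(|z|^2+y^2)+2\Re(\bar bz)+c=0$. The group
$\La$ acts compatibly on planes and matrices and preserves $q$. The plane
$\Sigma_0$ belongs to $v_0=\operatorname{diag}(1,-3)$. The bilinear form
$(v,v')=q(v+v')-q(v)-q(v')$ is integral, and $(v,v_0)=3a-c$. If $|(v,v')|>6$, the
two planes are disjoint and
\begin{equation}\label{distance}
\cosh(\text{distance})=|(v,v')|/6.
\end{equation}
Let $\CP$ be a $\La(\ell)$-orbit in the set of planes $\la\Sigma_0$, $\la\in\La$.
Define $L>0$ by $\cosh2L=\ell^2/6-1$.

\begin{lemma}\label{planes}
{\rm(cf. \cite{Mil})}
Distinct planes of $\CP$ have distance at least $2L$. No plane of $\CP$ meets a
horoball $\la\{y>2\}$ with $\la\in\La$.
\end{lemma}

\prf
As $\La(\ell)$ is normal, we may assume that the two planes belong to $v_0$ and
$v=v_0+w$ with $0\ne w\equiv0\bmod\ell$. Then $q(w)=6-(v,v_0)=-(w,v_0)$ is divisible
by $\ell^2$. If it were zero, the entries of $w$ would satisfy $c=3a$ and
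$|b|^2=3a^2$, which forces $w=0$. So $|(v,v_0)|\ge\ell^2-6$, and (\ref{distance})
applies. Further, $q(v)=3$ implies $a\ne0$. So every plane $\la\Sigma_0$ is a
hemisphere of radius $\sqrt3/|a|<2$.
\qed

Let $s(P)$ be the distance from $P$ to the union of the planes in $\CP$. Put
$\Omega=\{s>0\}$ and $\chi=\min(s,1)$.

\begin{lemma}\label{poincare}
{\rm(Poincar\'e inequality after cutting)}
There is an absolute constant $0<\tau<1$ such that for large $\ell$, admissible
$\sigma$, and every $\La(\ell)$-equivariant $f\colon\Omega\to\sigma$ with $f$ and
$\nabla f$ square integrable,
$$
\tau\norm{f-f^\circ}_2^2\le\norm{\nabla f}_2^2.
$$
\end{lemma}

\prf
The set $\{0<s<L\}$ is a disjoint union of geodesic segments normal to the
planes, and its volume element is $\cosh^2s\,ds$ times the area element of the
planes. On each segment the Cauchy--Schwarz inequality and
$\int_0^\infty\cosh^{-2}s\,ds=1$ give
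$$
\norm{f(s_1)}^2\le2\norm{f(s_2)}^2+2\int_0^L\norm{f'(s)}^2\cosh^2s\,ds.
$$
We integrate over $0<s_1<1$, over $L-1<s_2<L$, and over the segments modulo
$\La(\ell)$. This yields
\begin{equation}\label{collar}
\norm{{\bf1}_{s<1}f}_2\ll\norm{\nabla f}_2+e^{-L}\norm f_2.
\end{equation}
We may assume $f^\circ=0$. The function $\chi f$ has a square integrable gradient
across the planes, so Lemma \ref{gap} applies to it. Hence
$$
\norm f_2\le\norm{f-(\chi f)^\circ}_2
\ll\norm{f-\chi f}_2+\norm{\nabla(\chi f)}_2
\ll\norm{\nabla f}_2+e^{-L}\norm f_2.
$$
For large $\ell$ the last term can be absorbed.
\qed

From now on $\ell$ is large. Let $C$ be a component of $\Omega$ and let $\La_C$ be
its stabilizer in $\La(\ell)$. Apply Lemma \ref{poincare} to locally constant
functions. For trivial $\sigma$ it shows that $\La(\ell)$ is transitive on the
components. So $\La(\ell)$-equivariant functions on $\Omega$ are the same as
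$\La_C$-equivariant functions on $C$. For general admissible $\sigma$ it then shows
\begin{equation}\label{sameinv}
\sigma^{\La_C}=\sigma^{\La(\ell)}.
\end{equation}

The walls of the convex set $C$ have mutual distance at least $2L$. So the
reflections in these walls generate a discrete group $\CR$, the translates of
$\bar C$ under $\CR$ tile $\H$, and $\CR$ permutes the tiles simply transitively.
The group $\La_C$ normalizes $\CR$. Therefore
$$
\tilde\Ga=\CR\rtimes\La_C
$$
is a discrete group of isometries, and $\tilde\Ga\backslash\H=\La_C\backslash\bar C$
has the same volume as $M$. Let $\tilde\eta$ be the representation of $\tilde\Ga$
which is trivial on $\CR$ and equals $\eta$ on $\La_C$. Put
$$
\Ga=G\cap\ker\tilde\eta.
$$
Let $L^2(\tilde\eta)$ be the space of $\tilde\eta$-equivariant functions on $\H$
whose restriction to $C$ has finite norm $\norm\cdot_2$.

\begin{proposition}\label{lattice}
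The group $\Ga$ is a non-arithmetic lattice in $G$. The space $L^2(\tilde\eta)$ is
the Hilbert sum of finite dimensional eigenspaces of $\Delta$, whose eigenvalues
form a discrete set. The coordinates of the eigenfunctions are cusp forms for $\Ga$.
\end{proposition}

\prf
By Lemma \ref{invariants} the index of $\Ga$ in $\tilde\Ga$ is finite. Let
$v=\la v_0$ define a wall of $C$. By (\ref{sameinv}) for $\sigma=\C[\La/\La(3)]$,
the groups $\La_C$ and $\La(\ell)$ have the same image in $\La/\La(3)$. Choose
$\ga\in\La_C$ congruent to $\la T_{\ell^2}\la^{-1}$ modulo $\La(3)$. Then
$$
(\ga v,v)\equiv(T_1v_0,v_0)=5\pmod3.
$$
In particular $\ga v\ne\pm v$, so $\ga v$ defines a second wall of $C$. The product
of the two reflections lies in $\Ga$. It translates by twice the distance of the
walls, so by (\ref{distance}) its trace is $\pm(\ga v,v)/3$. This is not an
algebraic integer, and $\Ga$ is non-arithmetic by (F4).

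By Lemma \ref{planes} every cusp of $\Ga$ is $\tilde\Ga$-equivalent to a point
$\la\infty$ with $\la\in\La$ and $\la\{y>2\}\subset C$. For such $\la$ we have
$\la U\la^{-1}\subset\La_C$. The mean of an element of $L^2(\tilde\eta)$ over a
horosphere at $\la\infty$ is fixed by $\eta(\la U\la^{-1})$, so it vanishes by Lemma
\ref{invariants}. The remaining claims follow from (F3).
\qed

\section{Small eigenvalues}

The group $\tilde\Ga$ is contained in the group generated by $\La$ and $r_0$. So it
has a unitary representation $\rho=V\otimes\tilde\eta$ on $W$, given on finite
sums of the $W_k$ by
\begin{equation}\label{rho}
(\rho(\ga)A)(P)=\tilde\eta(\ga)\,A(\ga^{-1}P).
\end{equation}
On $\La_C$ it agrees with the action of $\La$, and there it preserves every $W_k$.
Define $L^2(\rho)$ in the same way as $L^2(\tilde\eta)$, and let $\Delta$ be the
self-adjoint operator on it which belongs to the form $\norm{\nabla\Phi}_2^2$.
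Operators on $W$ which commute only with $\La_C$, such as $B$, will be applied to the
restriction of $\Phi$ to $C$.

\begin{lemma}\label{small}
For large $\ell$ the spectrum of $\Delta$ on $L^2(\rho)$ in $[0,\tau)$ consists of
$\dim I$ eigenvalues, counted with multiplicity. They are positive and
$O(\ell^{-2})$.
\end{lemma}

\prf
By Lemmas \ref{invariants} and \ref{poincare} we have
$\norm{\nabla\Phi}_2^2\ge\tau\norm\Phi_2^2$ on the subspace $\Phi^\circ=0$, whose
codimension is $\dim I$. For $A\in I$ the function $\chi A$ on $C$ vanishes on the
walls, so it extends to an equivariant function in the form domain. By
(\ref{collar}) with $f=1$ its Rayleigh quotient is $O(e^{-2L})=O(\ell^{-2})$. The
min-max principle gives everything except positivity.

An eigenfunction with eigenvalue $0$ is a constant $A\ne0$ fixed by $\tilde\Ga$. By
(\ref{sameinv}) it lies in $I$. Then the function $|A(P)|$ is invariant under both
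$\La$ and $\Ga$. It is not constant, as it is nonzero and tends to $0$ for
$y\to\infty$. Its stabilizer in $G$ is thus a proper closed subgroup containing
$\La$. By the Borel density theorem the Lie algebra of this subgroup is an ideal,
so the subgroup is discrete. Then $\La$ and $\Ga$ are commensurable, contrary to
Proposition \ref{lattice}.
\qed

We write these eigenvalues as $1-\nu^2$, so that
\begin{equation}\label{nu}
0<1-\nu\ll\ell^{-2},
\end{equation}
and denote the eigenspaces by $\CE_\nu$. The next lemma uses Agmon's method
\cite{Agm} with a weight which is an operator on $W$.

\begin{lemma}\label{agmon}
{\rm(Decay in the level)}
For large $\ell$ every $\Phi\in\CE_\nu$ satisfies $\norm{B\Phi}_2<\infty$.
\end{lemma}

\prf
Let $B_N$ be the bounded operator which equals $3^{7\min(k,N)}$ on $W_k$. If $r$ is
the reflection in a wall of $C$, then (\ref{band}) gives
$\norm{B_N\rho(r)B_N^{-1}}\le2\cdot3^7$. For $P\in\bar C$ put
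$\beta(P)=\frac12\max(0,1-s(P)/L)$ and
$$
H(P)=(1-\beta(P))\,B_N^2+\beta(P)\,\rho(r)B_N^2\rho(r),
$$
where $r$ is the reflection in the nearest wall. That wall is unique when
$\beta(P)>0$. We have $H(\ga P)=\rho(\ga)H(P)\rho(\ga)^{-1}$ for $\ga\in\La_C$. On the
wall fixed by $r$ we have $\beta=\frac12$, so there $H$ commutes with $\rho(r)$.
Hence the same rule with $\ga\in\tilde\Ga$ extends $H$ to a bounded Lipschitz
function on $\H$, and $H\Phi$ lies in the form domain. On $C$ we have, uniformly in $N$,
$$
H\ge\tfrac12B_N^2,\qquad\norm{B_N^{-1}HB_N^{-1}}\ll1,\qquad
\norm{B_N^{-1}(\nabla H)B_N^{-1}}\ll L^{-1}.
$$
Put $X=\norm{B_N\nabla\Phi}_2$ and $Y=\norm{B_N\Phi}_2$. The identity
$\ip{\nabla\Phi,\nabla(H\Phi)}=(1-\nu^2)\ip{\Phi,H\Phi}$ now gives
$X^2\ll\ell^{-2}Y^2+L^{-1}XY$, and so $X\ll L^{-1}Y$.

The operator $B_N$ is self-adjoint and preserves $I$, so
$(B_N\Phi)^\circ=B_N\Phi^\circ$. Lemma \ref{poincare}, applied to $B_N\Phi$, gives
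$$
Y\le\norm{B_N\Phi^\circ}+\tau^{-\frac12}X\le\norm{B\Phi^\circ}+O(L^{-1})\,Y.
$$
Here $\norm{B\Phi^\circ}$ is finite, since $I$ lies in a finite sum of the $W_k$. For
large $\ell$ we get $Y\le2\norm{B\Phi^\circ}$. Now let $N\to\infty$.
\qed

Suppose that $\{y>2\}\subset C$, and let $\Pi_U$ be the orthogonal projection of $W$
onto $W^U$. For $\Phi\in\CE_\nu$ the mean of $\Pi_U\Phi(z,y)$ over $z\in\C/\ell\CO$ is
a combination of $y^{1+\nu}$ and $y^{1-\nu}$. Since $\Phi$ is square integrable, it
equals $c(\Phi)\,y^{1-\nu}$ with $c(\Phi)\in W^U$. We call $c(\Phi)$ the
\emph{constant term}. By Lemma \ref{agmon} it lies in the domain of $B$.

\begin{lemma}\label{constantterm}
For large $\ell$ one can choose $\CP$ and $C$ such that $\{y>2\}\subset C$ and
$c(\Phi)\ne0$ for some $\nu$ and some $\Phi\in\CE_\nu$.
\end{lemma}

\prf
Start with any $\CP$, any $C$ and any $\Phi\in\CE_\nu$ of norm $1$. For $\la\in\La$ we
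may replace these by $\la^{-1}\CP$, $\la^{-1}C$ and $P\mapsto\la^{-1}\Phi(\la P)$, where
$\la^{-1}$ acts on $W$ through the representation of $\La$. Suppose that the
resulting constant term vanishes for every $\la$ with $\la\{y>2\}\subset C$. Then
$\Phi$ is orthogonal to the constant $\Phi^\circ\in I$ on the images of these horoballs
in $M$. The images form the preimage of a fixed open subset of $\La\backslash\H$, so
they fill a proportion $\kappa>0$ of $M$ which is independent of $\ell$. Hence
$\norm{\Phi-\Phi^\circ}_2^2\ge\kappa\norm{\Phi^\circ}^2$. But Lemmas \ref{poincare} and
\ref{small} give $\norm{\Phi-\Phi^\circ}_2\ll\ell^{-1}$, a contradiction for large $\ell$.
\qed

We fix such a choice. Then $\infty$ is a cusp of $\Ga$. From now on implied constants
may depend on $\ell$ and on the functions considered. If $\norm{B\Phi}_2<\infty$, define
$$
\ev\Phi(P)=\Phi(P)(P),\qquad P\in C.
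$$
By (\ref{evbound}) and (\ref{rho}) this extends to an element of $L^2(\tilde\eta)$.

\begin{theorem}\label{infinite}
Let $\ell$ be large and let $\Phi\in\CE_\nu$ have $c(\Phi)\ne0$. Then $\ev\Phi$ has
nonzero components in infinitely many eigenspaces of $\Delta$.
\end{theorem}

\prf
Put $c=c(\Phi)$ and $F=\ev\Phi$. By Lemma \ref{injective} there is $\xi\ne0$ with
$\alpha_c(\xi)\ne0$. The functions $c_k$ and $F$ are periodic under $24\ell\CO$, so
$\xi\in(24\ell)^{-1}\CO$. Let $F_\xi(y)$ be the Fourier coefficient of $F$ at $\xi$.
We claim that there is a vector $Q\in\eta$ with
\begin{equation}\label{cuspasymp}
e^{2\pi|\xi|y}F_\xi(y)=Q\,y+\alpha_c(\xi)\,y^{\frac32-\nu}+O(1)
\end{equation}
for almost all large $y$. If $F$ were a finite sum of eigenfunctions, the left hand
side would be $O(y^{1/2})$ by (\ref{fourier}). This is incompatible with
(\ref{cuspasymp}), because $\frac12<\frac32-\nu<1$ by (\ref{nu}). So it suffices to
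prove the claim.

For $y>2$ write $\Phi_k(P)$ in the form (\ref{theta}), with coefficients
$\phi_k(P,m)\in\eta$. As a function of $P$, each of them is an eigenfunction with
eigenvalue $1-\nu^2$. It is periodic under $2d_k\ell\CO$ and bounded by
$d_k^{1/2}\norm{\Phi_k(P)}$. Let $p_{k,m}(y)$ be its Fourier coefficient at
$\zeta=\xi-\xi_m$, where $\xi_m=m^2/2d_k$. For almost all $y>2$ the function
$\norm{B\Phi(\cdot,y)}$ is square integrable on $\C/\ell\CO$, and then
\begin{equation}\label{convolution}
F_\xi(y)=\sum_k\sum_{m\ne0}y^{\frac12}e^{-2\pi|\xi_m|y}\,p_{k,m}(y).
\end{equation}
Fix one such height $y_0$. Then $p_{k,m}(y_0)\ll d_k^{1/2-7}$.

The terms of (\ref{convolution}) with $\zeta=0$ add up to
$\alpha_c(\xi)y^{3/2-\nu}e^{-2\pi|\xi|y}$. For $\zeta\ne0$, square integrability shows
that $p_{k,m}(y)$ is a multiple of $yK_\nu(2\pi|\zeta|y)$. Put
$\omega(x)=(2x/\pi)^{1/2}e^xK_\nu(x)$. From $K_{1/2}\le K_\nu\le K_{3/2}$ we get
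$1\le\omega(x)\le1+1/x$. After multiplication by $e^{2\pi|\xi|y}$, the term of
(\ref{convolution}) with index $(k,m)$ becomes
\begin{equation}\label{term}
Q_{k,m}\,y\,e^{-2\pi D(y-y_0)}\,\omega(2\pi|\zeta|y),\qquad
D=|\xi_m|+|\zeta|-|\xi|\ge0,
\end{equation}
where
$$
Q_{k,m}=\frac{p_{k,m}(y_0)\,e^{2\pi(|\xi|-|\xi_m|)y_0}}
{y_0^{1/2}\,\omega(2\pi|\zeta|y_0)},\qquad\sum_m|Q_{k,m}|\ll d_k^{-\frac{11}2}.
$$

We have $|\zeta|\gg d_k^{-1}$. Moreover, $D>0$ implies $D\gg d_k^{-4}$. To see this we
may assume $D\le1$, so that $\xi_m$ and $\zeta$ are bounded. The number
$w=\xi_m\bar\zeta$ lies in $(4\ell d_k^2)^{-1}\CO$, and
$$
D\,(|\xi_m|+|\zeta|+|\xi|)=2(|w|-\Re w).
$$
If $w$ is real, it is negative and the right hand side is $4|w|\gg d_k^{-2}$. Otherwise
the right hand side is at least $(\Im w)^2/|w|\gg d_k^{-4}$.

Now let $y\ge2y_0$. If $D=0$, then (\ref{term}) equals $Q_{k,m}\,y+O(d_k|Q_{k,m}|)$.
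If $D>0$, then $ye^{-\pi Dy}\le1/D$ shows that (\ref{term}) is $O(d_k^5|Q_{k,m}|)$.
Since $\sum_kd_k^{5-11/2}$ converges, summation gives (\ref{cuspasymp}).
\qed

\section{Incomplete Eisenstein series}

The restriction of $\eta$ to $U$ is a sum of characters, so $W_k^U$ is spanned by pure
tensors. By Lemma \ref{constantterm} we can therefore fix $k_0$ and a $U$-fixed vector
\begin{equation}\label{A}
A=\theta_\phi\otimes{\bf e}\in W_{k_0}
\end{equation}
with $\ip{A,c(\Phi)}\ne0$ for some $\nu$ and some $\Phi\in\CE_\nu$. Fix a nonzero smooth
function $g\ge0$ with compact support in $(0,1)$. For $t\ge0$ put
$h_t(y)=y\,g(t+\log y)$ and
$$
E_t(P)=\sum_{\ga\in U\backslash\tilde\Ga}h_t(y(\ga P))\,\rho(\ga)^{-1}A.
$$
The sum is locally finite. The function $E_t$ is smooth, $\rho$-equivariant and
compactly supported modulo $\tilde\Ga$, locally uniformly in $t$. Define the absolute
constant $\delta>0$ by $1-2\delta=\sqrt{1-\tau}$.

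\begin{lemma}\label{wave}
{\rm(cf. \cite{LP})}
There are $\Phi_\nu\in\CE_\nu$, independent of $t$, such that
$$
E_t=\sum_\nu e^{\nu t}\Phi_\nu+E_t',\qquad\norm{E'_t}_2\ll e^{(1-2\delta)t}.
$$
For at least one $\nu$ we have $c(\Phi_\nu)\ne0$.
\end{lemma}

\prf
For $\Phi\in\CE_\nu$ unfolding gives
\begin{equation}\label{unfold}
\ip{E_t,\Phi}=\frac{\ell^2}{\vol M}\,\ip{A,c(\Phi)}\,e^{\nu t}\int g(x)e^{-\nu x}\,dx.
\end{equation}
So the projection of $E_t$ to $\CE_\nu$ has the form $e^{\nu t}\Phi_\nu$. By the choice
of $A$ some $\Phi_\nu$ is nonzero, and (\ref{unfold}) with $\Phi=\Phi_\nu$ then shows
$c(\Phi_\nu)\ne0$.

We have $\partial_t^2h_t=(1-\Delta)h_t$. So $E_t$ and the remainder $E_t'$ satisfy the
same wave equation in $L^2(\rho)$, and
$$
E_t'=\cosh\big(t\sqrt{1-\Delta}\big)E_0'
+\frac{\sinh\big(t\sqrt{1-\Delta}\big)}{\sqrt{1-\Delta}}\,\partial_tE'_t\big|_{t=0}.
$$
On the orthogonal complement of the $\CE_\nu$ we have $1-\Delta\le(1-2\delta)^2$ by
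Lemma \ref{small}. The bound follows from the spectral theorem.
\qed

\begin{lemma}\label{level}
For $P\in C$ the component of $E_t(P)$ in $W_k$ vanishes if $k>k_0+1+\frac{t+2}{2L}$.
\end{lemma}

\prf
If $h_t(y(\ga P))\ne0$, then $e^{-t}<y(\ga P)<3$. The vertical segment from
$\ga P\in\ga C$ to height $3$ ends in $C$ and has length at most $t+2$. By Lemma
\ref{planes} it crosses $j\le1+\frac{t+2}{2L}$ walls of the tiling. So
$\ga=r_1\cdots r_j\la$ with reflections $r_i$ in walls of $C$ and $\la\in\La_C$. Now
apply (\ref{band}).
\qed

\begin{theorem}\label{asymptotic}
For large $\ell$ one has in $L^2(\tilde\eta)$, as $t\to\infty$,
$$
\ev E_t=\sum_\nu e^{\nu t}\ev\Phi_\nu+O\big(e^{(1-\delta)t}\big).
$$
\end{theorem}

\prf
Let $N=\lceil\delta t/\log6\rceil$ and let $\Pi$ be the projection of $W$ onto
$W_1\oplus\cdots\oplus W_N$. Take $\ell$ so large that $1/2L<\delta/\log6$. For large $t$,
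Lemma \ref{level} gives $E_t=\Pi E_t$ on $C$. Hence on $C$,
$$
\ev E_t-\sum_\nu e^{\nu t}\ev\Phi_\nu
=\ev(\Pi E_t')-\sum_\nu e^{\nu t}\ev\big((1-\Pi)\Phi_\nu\big).
$$
By (\ref{evbound}) and Lemma \ref{wave} the first term on the right has norm
$\ll6^Ne^{(1-2\delta)t}\ll e^{(1-\delta)t}$. By (\ref{evbound}) and Lemma \ref{agmon} each
of the others has norm
$\ll e^t(6/3^7)^N\norm{B\Phi_\nu}_2\ll e^t6^{-N}\le e^{(1-\delta)t}$.
\qed

\section{A counterexample}

\begin{theorem}\label{main}
For every $\eps>0$ there are a non-arithmetic lattice $\Ga\subset\PSL_2(\C)$ with a cusp
at $\infty$, a positive integer $d$, and a sequence of cusp forms for $\Ga$ with
eigenvalues tending to infinity, each of which satisfies
$$
\sum_{m\in\CO,\ 0<|m|^2\le X}\left|a\left(\frac{m^2}{2d}\right)\right|
\ \gg\ X^{\frac32-\eps}
$$
for all large $X$. In particular, each of them has $|a(\xi)|\gg|\xi|^{\frac12-\eps}$ for
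infinitely many $\xi$, and (\ref{RP}) is false for non-arithmetic lattices.
\end{theorem}

\prf
We may assume $\eps<\frac12$. Choose the prime $\ell$ so large that the preceding
results hold and that, by (\ref{nu}), every $\nu$ exceeds $1-\min(\eps,\delta)$. Let $\Ga$
be the lattice of Proposition \ref{lattice}, let $A$ be as in (\ref{A}), and put
$d=d_{k_0}$ and $\xi_m=m^2/2d$.

By Lemma \ref{wave} and Theorem \ref{infinite} there are eigenfunctions
$f\in L^2(\tilde\eta)$ with arbitrarily large eigenvalue $1-\mu^2$ for which the numbers
$\ip{\ev\Phi_\nu,f}$ do not all vanish. Take any such $f$ with eigenvalue greater than
$1$, and let $\nu$ be maximal with $\ip{\ev\Phi_\nu,f}\ne0$. Theorem \ref{asymptotic} gives
\begin{equation}\label{lower}
|\ip{\ev E_t,f}|\gg e^{\nu t}\qquad\text{for large }t.
\end{equation}

The coordinate $u(P)=\ip{f(P),{\bf e}}$ is a cusp form for $\Ga$. Let $a(\xi)$ be its
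coefficients. By (\ref{rho}),
$$
\ev E_t(P)=\sum_{\ga\in U\backslash\tilde\Ga}
h_t(y(\ga P))\,\theta_\phi(\ga P)\,\tilde\eta(\ga)^{-1}{\bf e}.
$$
We unfold and insert (\ref{fourier}) and (\ref{theta}). This shows that
$\ip{\ev E_t,f}$ equals
$$
\frac{\ell^2}{\vol M}\sum_{m\ne0}\phi(m)\,\overline{a(\xi_m)}
\int_0^\infty g(t+\log y)\,y^{\frac12}e^{-2\pi|\xi_m|y}K_\mu(2\pi|\xi_m|y)\,\frac{dy}y.
$$
Here $\mu$ is imaginary and nonzero, so $K_\mu$ is real and bounded on $(0,\infty)$. Thus
(\ref{lower}) implies
$$
\sum_{m\ne0}|a(\xi_m)|\exp\big(-2\pi|\xi_m|e^{-t}\big)\gg e^{(\nu+\frac12)t}.
$$
By the Hecke bound the terms with $|m|^2>t^2e^t$ contribute $O(1)$. With $X=t^2e^t$ the
claim follows, since $\nu+\frac12>\frac32-\eps$.
\qed

\begin{remark}{\rm
\begin{enumerate}
\item[(i)] By H\"older's inequality the forms of Theorem \ref{main} satisfy
$\sum_{|\xi|\le X}|a(\xi)|^p\gg X^{1+p(\frac12-\eps)}$ for $p\ge1$. For given $p>2$ and
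small $\eps$ the exponent exceeds $2$. So for non-arithmetic lattices the bound
(\ref{meansquare}) does not extend to any higher moment, even with an extra factor
$X^{o(1)}$.
\item[(ii)] The proof uses that the series (\ref{theta}) are functions of weight zero
on $\H$. Their analogues on the upper half plane have weight $\frac12$, and the argument
gives no counterexample for Maa\ss\ forms of weight zero on Fuchsian groups.
\end{enumerate}
}\end{remark}

\end{document}
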